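\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage{fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\caC}{{\mathcal C}}
\newcommand{\caE}{{\mathcal E}}
\newcommand{\caK}{{\mathcal K}}
\newcommand{\caO}{{\mathcal O}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\ep}[1]{\mathrm{e}^{#1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\newcommand{\ket}[1]{\vert #1\rangle}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\bfe}{{\mathbf e}}
\newcommand{\Estep}{\caE_{\mathrm{step}}}
\newcommand{\Echeck}{\caE_{\mathrm{check}}}

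\begin{document}

\title{Irrational magnetization plateaux in quantum spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct translation invariant spin-$1/2$ chains with finite range, axially symmetric interactions whose zero temperature magnetization curve has a plateau at an irrational value. In fact, every number in $(-1/2,1/2)$ that is computable in polynomial time is the height of a plateau. Hence the Oshikawa-Yamanaka-Affleck quantization rule does not hold for all spin chains, and a one-dimensional lattice system with finite range interactions can be incompressible at irrational filling. The Hamiltonians are frustration free and have integer matrix elements. They simulate an infinite hierarchy of chains, which measure the charge of an interval with a precision that improves faster than their energy scale decreases.
\end{abstract}

\maketitle

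\section{Introduction}\label{sec:intro}

A spin chain that conserves the total $S^z$ has a magnetization plateau if its ground state magnetization per site $m$ is constant over an interval of magnetic fields. In the language of particles, the chain is then incompressible. Oshikawa, Yamanaka and Affleck~\cite{OYA} argued that the plateaux of a translation invariant spin-$S$ chain are quantized according to
\begin{equation}\label{OYA}
n(S-m)\in\bbZ,
\end{equation}
where $n$ is the period of the ground state, see also~\cite{Totsuka}. In particular, plateaux should occur at rational values only.

The rule~\eqref{OYA} is a theorem for periodic ground states with a spectral gap, by the twist argument of Lieb, Schultz and Mattis~\cite{LSM,AffleckLieb,YOA,Tasaki}. A plateau is a weaker property, because it only concerns excitations that change the magnetization, and the twist does not change it. This was pointed out in~\cite{OYA}, where the missing step is supplied by bosonization. It has remained unclear whether incompressibility alone forces $m$ to be rational.

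In this paper we show that it does not. For a dense set of irrational numbers $m$, which contains $1/\pi$ and all algebraic irrationals in $(-1/2,1/2)$, we construct a translation invariant spin-$1/2$ chain with finite range interactions and a plateau at $m$.

\subsection{The mechanism}\label{sub:mechanism}

We first describe the construction informally. Let $\rho=m+1/2$ be the desired density of up spins, which we call charges. We need a Hamiltonian for which every unit of charge above or below $\rho L$, in a chain of length $L$, costs a fixed amount of energy. There are three ingredients.
\begin{enumerate}
\item[$1)$] A \textbf{phase}. The configurations of low energy carry numbers $p_x\in[0,1)$ such that the charge between $x$ and $y$ is $\rho(y-x)-p_y+p_x$. Since charge is an integer, $p_x$ must advance by $\rho$ per site, modulo $1$. Only finitely many digits of $p_x$ can be stored near $x$, and rounding errors could add up to a change of density. We therefore store more digits on longer scales: $k^3$ digits in each cell of level $k$, which has length $2^{\caO(k^2)}$.
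\item[$2)$] A \textbf{simulation}. The phases of neighbouring cells of level $k+1$ must be compared, although these cells are very long. The chain of level $k$ does this by running a computation that measures the Hamiltonian of level $k+1$. That Hamiltonian in turn measures the one of level $k+2$, and so on. All levels are thus active everywhere at once, with finitely many states per site.
\item[$3)$] An \textbf{inequality} between energy and charge. A mismatch at level $k$ costs an energy of at least $2^{-\caO(k^2)}$. If the lower levels are intact, it displaces a charge of only about $2^{-k^3}$. The ratio of charge to energy is summable in $k$, and the inverse of the sum bounds the width of the plateau from below.
\end{enumerate}

\subsection{Earlier work}

Irrational plateaux are known when an irrational number is supplied from outside. It can be the density of a second conserved charge, which is held fixed~\cite{Cabra}, or the frequency of a quasi-periodic modulation of the couplings~\cite{Arlego}. Here the interaction is translation invariant and the energy is minimized over all states.

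Classical chains with finite range interactions always have periodic ground states~\cite{RadinSchulman}, so their plateaux are rational. Convex interactions of infinite range produce a devil's staircase, whose steps are again at the rationals~\cite{BakBruinsma}. Ground states of irrational density can be enforced by interactions of infinite range and arbitrarily fast decay~\cite{vanEnter}. However, enforcing a density is much less than producing a plateau: for fast decay, these ground states are destroyed by arbitrarily small chemical potentials~\cite{GM}. We refer to~\cite{Miekisz} for a review of this stability problem.

The techniques that we use come from several places. Self-simulating hierarchies were introduced by G\'acs for one-dimensional cellular automata~\cite{Gacs}. We follow the version with growing scales that Durand, Romashchenko and Shen developed for tilings of the plane~\cite{DRS}. The encoding of a computation in a ground state is due to Feynman and Kitaev~\cite{KSV}. It was adapted to chains in~\cite{AGIK,GottesmanIrani} and to many local clocks in~\cite{BreuckmannTerhal}. It has been used to organize a translation invariant chain into computing segments~\cite{BCLP}, and to simulate other Hamiltonians~\cite{KPBC}. Our measurement of a local term by a reversible circuit with ancillas in the state $\ket{+}$ is of the type introduced in~\cite{BBT}. What we add is a self-simulation of quantum chains with an energy bound that holds for all states and is additive over defects, Proposition~\ref{prop:step}, and its use to control the charge, Proposition~\ref{prop:drift}.

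\section{The plateau theorem}\label{sec:theorem}

We fix the setting in Section~\ref{sec:setting} and state the result in Section~\ref{sec:main}. Section~\ref{sec:comments} explains how the rule~\eqref{OYA} is evaded, and shows that classical chains cannot evade it, even with exponentially decaying interactions. The construction is in Section~\ref{sec:hierarchy} and the proof in Section~\ref{sec:proof}.

\subsection{Preliminaries}\label{sec:setting}

Each site $x\in\bbZ$ carries a space $\bbC^2$, whose basis $\ket0,\ket1$ consists of the eigenvectors of the charge $Q_x=S^z_x+1/2$. An \emph{interaction of range $R$} is a self-adjoint operator $h$ acting on the sites $0,\ldots,R-1$. It \emph{conserves charge} if it commutes with $Q_0+\cdots+Q_{R-1}$. We write $\tau_x$ for the translation by $x$ and set, for $L\geq R$,
\begin{equation*}
H_{[L]}=\sum_{x=0}^{L-R}\tau_x(h),\qquad Q_{[L]}=\sum_{x=0}^{L-1}Q_x.
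\end{equation*}
The Hamiltonian $H_{[L]}^{\mathrm{per}}$ of the ring is the sum of all $L$ cyclic translates of $h$.

A real number $\rho$ is \emph{computable in polynomial time} if some algorithm, given $n$, returns a dyadic rational within $2^{-n}$ of $\rho$ in a time polynomial in $n$. All real algebraic numbers have this property, and so do $1/\pi$ and $1/\mathrm e$.

\subsection{The plateau theorem}\label{sec:main}

\begin{thm}\label{thm:main}
Let $\rho\in(0,1)$ be computable in polynomial time. There are a charge conserving interaction $h\geq0$ of finite range $R$, with integer matrix elements, and constants $\Delta>0$, $C<\infty$, such that for all $L\geq R$,
\begin{equation}\label{main}
\ker H_{[L]}\neq\{0\}\qquad\text{and}\qquad H_{[L]}\geq\Delta\,\vert Q_{[L]}-\rho L\vert-C.
\end{equation}
\end{thm}

The ground state energy per site, as a function of the density, therefore has a cusp at $\rho$. In terms of the magnetic field $\mu$, we obtain the following.

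\begin{cor}\label{cor:plateau}
Let $|\mu|<\Delta$. Every ground state of $H_{[L]}-\mu Q_{[L]}$ or of $H^{\mathrm{per}}_{[L]}-\mu Q_{[L]}$ lies in the spectral subspace
\begin{equation*}
\vert Q_{[L]}-\rho L\vert\leq\frac{2C+R\norm h}{\Delta-|\mu|}.
\end{equation*}
In particular, as $L\to\infty$, the magnetization per site converges to $\rho-1/2$ for all $\mu\in(-\Delta,\Delta)$.
\end{cor}
\begin{proof}
We have $H_{[L]}\leq H^{\mathrm{per}}_{[L]}\leq H_{[L]}+R\norm h$. Let $H$ be either of the two Hamiltonians, and let $X=Q_{[L]}-\rho L$, which commutes with $H$. By~\eqref{main}, $|X|\leq C/\Delta$ on the kernel of $H_{[L]}$. Hence the lowest eigenvalue of $H-\mu X$ is at most $C+R\norm h$. On the other hand, $H-\mu X\geq(\Delta-|\mu|)|X|-C$.
\end{proof}

\subsection{Comments}\label{sec:comments}

\subsubsection{The period of the ground state}
For irrational $\rho$, no integer $n\geq 1$ satisfies~\eqref{OYA}. The reason is that the ground states have no period in the sense of that rule. This follows from the relation between bounded charge fluctuations and symmetry breaking found in~\cite{AGL}.

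\begin{cor}
Let $\rho$ be irrational and $|\mu|<\Delta$. Let $\omega$ be a $\tau_n$-invariant state of the infinite chain that minimizes the energy per site of the interaction $h-\mu Q_0$. Then $\omega$ is not clustering: there are local observables $A,A'$ such that $\omega(A\,\tau_{jn}(A'))$ does not converge to $\omega(A)\omega(A')$ as $j\to\infty$.
\end{cor}
\begin{proof}
Let $e$ and $\rho'$ be the averages of $\omega(\tau_x(h))$ and $\omega(Q_x)$ over a period. By~\eqref{main} we have $e\geq\Delta|\rho'-\rho|$, while comparison with the kernel of $H_{[L]}$ gives $e-\mu(\rho'-\rho)\leq0$. Hence $e=0$, and $\omega$ is supported in the kernel of every $H_{[L]}$. The joint distribution of the charges $\eta=(\eta_x)_{x\in\bbZ}$ in $\omega$ therefore satisfies $|\sum_{x=0}^{L-1}(\eta_x-\rho)|\leq C/\Delta$ almost surely, for all $L\geq R$. Let
\begin{equation*}
f(\eta)=\limsup_{j\to\infty}\sum_{x=0}^{jn-1}(\eta_x-\rho).
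\end{equation*}
Since the charges are integers, shifting $\eta$ by $n$ sites multiplies $\ep{2\pi\iu f}$ by $\ep{2\pi\iu n\rho}\neq1$. The distribution is thus not mixing.
\end{proof}

\subsubsection{Classical chains}
The off-diagonal terms of $h$ are essential, and they cannot be traded for classical interactions with exponential tails. We include the short proof for lack of a reference. It is not used later. Let $S$ be the shift on $\{0,1\}^\bbZ$. We call a function on this space H\"older if its values at two configurations that agree on $[-r,r]$ differ by $\caO(\ep{-cr})$ for some $c>0$.

\begin{prop}
Let $\Phi$ be H\"older and $\Delta>0$. Assume that $\int\Phi\dd\lambda\geq\Delta|\int\eta_0\dd\lambda-\rho|$ for every $S$-invariant probability measure $\lambda$, and that $\int\Phi\dd\lambda_0=0$ for one such measure. Then $\rho$ is rational.
\end{prop}
\begin{proof}
We use the Ma\~n\'e-Conze-Guivarc'h lemma, see~\cite{Jenkinson}: if a H\"older function $\Psi$ has nonnegative integral for all invariant measures, then $\Psi\geq u\circ S-u$ for some H\"older function $u$. It applies to $\Phi\pm\Delta(\eta_0-\rho)$. Both functions have zero integral for $\lambda_0$, so both inequalities are equalities $\lambda_0$-almost surely. Subtracting them, we find a H\"older function $u$ with $\eta_0-\rho=u\circ S-u$ almost surely. Then $\theta=u \bmod 1$ satisfies $\theta\circ S=\theta-\rho$.

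If $\rho$ is irrational, $\theta$ is uniformly distributed and generates a factor of zero entropy. Conditioning on $\theta$ then leaves the entropy per site of $\lambda_0$ unchanged, so the mutual information of $\theta$ and $(\eta_x)_{|x|\leq r}$ is $o(r)$. But $(\eta_x)_{|x|\leq r}$ confines $\theta$ to an arc of length $\caO(\ep{-cr})$, so the mutual information is at least $cr-\caO(1)$. This is a contradiction.
\end{proof}

\subsubsection{Other settings}
By the Jordan-Wigner transformation, Theorem~\ref{thm:main} holds for spinless fermions with a finite range interaction that conserves the particle number. By grouping $R$ sites into one, it also gives a chain with nearest neighbour interactions that is incompressible at the filling $R\rho$.

\subsubsection{Limitations}
The range $R$ is very large and $\Delta$ is very small. The interaction is designed for the purpose, and we do not claim that the plateau survives perturbations other than the magnetic field. The theorem rules out a general proof of~\eqref{OYA} from locality and symmetry, but it leaves open whether the rule holds for generic interactions.

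\section{The hierarchy of chains}\label{sec:hierarchy}

We fix $\rho$ as in Theorem~\ref{thm:main} and define a chain for each level $k\geq k_0$. The definition does not depend on the integer $k_0$, which we increase finitely many times along the way. The spin chain itself is an encoding of level $k_0$, and it is defined in Section~\ref{sec:final}. The parameters are
\begin{equation}\label{parameters}
\ell_k=8^k,\qquad \Lambda_k=\ell_0\ell_1\cdots\ell_{k-1},\qquad b_k=k^3,\qquad r_k=k^4,\qquad \epsilon_k=3\cdot2^{-b_k}.
\end{equation}
A cell of level $k$ stands for $\Lambda_k$ spins and stores $b_k$ digits of the phase. We take $k_0$ so large that $\ell_k\geq2^{12}$, $r_{k+1}<\ell_k$ and $(\ell_k+1)\epsilon_k<1/4$ for $k\geq k_0$. When $k$ is fixed, we write $\ell=\ell_k$, and a hat marks objects of level $k+1$.

\subsection{Cells and rules}

The content of a \emph{cell} of level $k$ is a \emph{static string} $\sigma\in\{0,1\}^{r_k}$ together with a \emph{dynamic string} $\xi\in\{0,1\}^{r_k}$. The static string is a classical parameter, and the dynamic string labels a basis vector of $r_k$ qubits.

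A \emph{rule} assigns to every pair $(\sigma,\sigma')$ a set of forbidden pairs $(\xi,\xi')$, and six involutions $V_1,\ldots,V_6$ of the set of all pairs $(\xi,\xi')$. We view the $V_j$ as permutation matrices, and we let $F$ be the diagonal projection onto the forbidden pairs. The interaction of two neighbouring cells is
\begin{equation}\label{hk}
h_k(\sigma,\sigma')=F+\sum_{j=1}^6(1-V_j),\qquad 0\leq h_k\leq13.
\end{equation}
A \emph{word} of level $k$ is a finite sequence $w=(\sigma_1,\ldots,\sigma_N)$ of static strings. Its Hamiltonian acts on $Nr_k$ qubits, and we set
\begin{equation*}
H_k(w)=\sum_{x=1}^{N-1}h_k(\sigma_x,\sigma_{x+1}),\qquad E_k(w)=\min\mathrm{Spec}\,H_k(w).
\end{equation*}
The rest of this section defines the rule.

\subsection{The static test}\label{sec:static}

A static string consists of the following fields, in this order: the \emph{phase} $p\in[0,1)$, given by $b_k$ binary digits with the most significant first; a second number $q$ of the same kind; an \emph{address} $a\in\{0,\ldots,\ell-1\}$; and a bit $s$. The remaining bits are unused. Let $\alpha_k$ be a dyadic rational with $|\alpha_k-\Lambda_k\rho|\leq2^{-b_k}$, obtained from the algorithm for $\rho$. Since $\log\Lambda_k=\caO(k^2)$, it is computed in a time polynomial in $k$.

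A pair $(\sigma,\sigma')$ passes the \emph{static test} if
\begin{enumerate}
\item[(i)] $a'\equiv a+1$ modulo $\ell$, and $q'=q$ unless $a=\ell-1$;
\item[(ii)] $p=q$ if $a=0$, and $s$ is the $(a+1)$-th digit of $q$ if $a<b_k$;
\item[(iii)] $\dist(p'-p-\alpha_k,\bbZ)\leq2\cdot2^{-b_k}$.
\end{enumerate}
If the pair fails the test, we set $F=1$ and $V_j=1$ for all $j$.

A \emph{colony} in a word is a sequence of $\ell$ consecutive cells with addresses $0,\ldots,\ell-1$, in which all neighbouring pairs pass the static test. The bits $s$ of its first $r_{k+1}$ cells form a static string $\hat\sigma$ of level $k+1$. In this way a sequence of consecutive colonies \emph{encodes} a word of level $k+1$. By~(i) and~(ii), the phase $\hat p$ of $\hat\sigma$ and the phase $p$ of the first cell of the colony have the same first $b_k$ digits, so that
\begin{equation}\label{refinement}
0\leq\hat p-p<2^{-b_k}.
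\end{equation}

\subsection{Machines and clocks}\label{sec:machines}

A dynamic string consists of a \emph{data bit} and two \emph{tracks}, numbered $0$ and $1$. Each track holds a \emph{work bit} and a \emph{clock symbol}. The data bits of the first $r_{k+1}$ cells of a colony are called its \emph{data}. They play the role of a dynamic string $\hat\xi$ of level $k+1$.

Suppose that two colonies are adjacent, and that the pair of cells at their junction passes the static test. Track $0$ of the left colony and track $1$ of the right colony then form a \emph{machine}. Its \emph{positions} are $y=0,\ldots,2\ell-1$, from left to right. Thus track $e$ of a cell with address $a$ has position $e\ell+a$. The two positions $y,y+1$ form \emph{slot} $y$.

Slots can be recognized locally, and we use the term for any pair of cells that passes the static test. If the left cell has address $a<\ell-1$, the pair has two slots: slot $a$ on track $0$ and slot $\ell+a$ on track $1$. If $a=\ell-1$, it has the single slot $\ell-1$, made of track $0$ of the left cell and track $1$ of the right cell.

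Each machine has a head that runs back and forth. Let $\pos(t)$ be the function of period $4\ell-2$ that takes the values $0,1,\ldots,2\ell-1,2\ell-2,\ldots,1$ for $t=0,\ldots,4\ell-3$. A period is called a round trip. The head makes $3\ell+2$ round trips, and we set
\begin{equation*}
T=(3\ell+2)(4\ell-2)<\ell^3,\qquad T_*=(3\ell+1)(4\ell-2),
\end{equation*}
so that the last round trip starts at time $T_*$. The clock symbols are $\triangleleft,\triangleright,\circ$ and the \emph{heads} $(t,\beta)$, where $t\in\{0,\ldots,T\}$ is the \emph{time} and $\beta\in\{0,1\}^2$ is the \emph{bus}. They take $\caO(k)$ bits, so all fields fit in $r_k$ bits. Bit patterns that code no symbol count as further symbols, which do not occur in legal clocks.

The $2\ell$ clock symbols of a machine form a \emph{legal clock of time $t$} if there is a head of time $t$ at position $\pos(t)$, all symbols to its left are $\triangleleft$, and all symbols to its right are $\circ$ if $t<2\ell$ and $\triangleright$ if $t\geq2\ell$. The symbol $\circ$ thus marks the positions that the head has not visited yet. Legal clocks of times $t$ and $t+1$ differ only at the positions $\pos(t)$ and $\pos(t+1)$. A pair of symbols in slot $y$ is \emph{allowed} if it occurs in slot $y$ of some legal clock.

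Two neighbouring machines share a colony, and they must not work on its data at the same time. We say that a cell violates the \emph{lock condition} if it has address $0$, its track $1$ does not show $\circ$, and its track $0$ does not show a head of time $0$. For two neighbouring machines with legal clocks, of time $t$ on the left and $t'$ on the right, the lock condition in the shared colony reads
\begin{equation}\label{lock}
t<\ell\quad\text{or}\quad t'=0.
\end{equation}

\subsection{The rule}\label{sec:rule}

\subsubsection{The circuit}
All machines of level $k$ execute the same circuit, which is chosen in Section~\ref{sec:selfreference}. Its wires are the bits of $\hat\sigma,\hat\sigma',\hat\xi,\hat\xi'$ in the two colonies, and the work bits at the positions $y<\ell$. The circuit has $\ell$ gates. Each gate is either the identity, or adds modulo $2$ to a target wire the product of at most two other wires, its controls. The static bits are never targets.

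The head does nothing during the first and the last round trip. In between, it spends three round trips on each gate, acting on the way out only. During the first it adds the controls to the bus, during the second it updates the target using the bus, and during the third it adds the controls to the bus again. This defines, for $0\leq t<T$, a permutation $g_t$ of the values of the bus and of the work and data bits at position $\pos(t)$, which may depend on the bit $s$ there. Let
\begin{equation*}
U(t)=g_{t-1}\cdots g_0.
\end{equation*}
Then $U(t)=1$ for $t\leq4\ell-2$, and $U(t)=U(T)$ for $t\geq T_*$. If the bus is initially $00$, then $U(T)$ applies the circuit and returns the bus to $00$.

\subsubsection{The checks}
The work bits at positions $0,1,2$ form the \emph{selector}, and the one at position $3$ is the \emph{flag}. Let $\ket\pm=(\ket0\pm\ket1)/\sqrt2$. A \emph{check} is a projection $P$ together with a time $t_P$. There are $\ell+1$ input checks:
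\begin{itemize}
\item the projection onto $\beta\neq00$, at time $0$;
\item the projection of the work bit at $y$ onto $\ket-$, at time $y$, for $y=0,1,2$;
\item the projection of the work bit at $y$ onto $\ket1$, at time $y$, for $3\leq y<\ell$.
\end{itemize}
There are four output checks:
\begin{itemize}
\item the projection of the work bit at $y$ onto $\ket-$, at time $T_*+y$, for $y=0,1,2$;
\item the projection of the flag onto $\ket1$, at time $T_*+3$.
\end{itemize}
Each check acts where the head is at time $t_P$. It is \emph{active} in slot $y$ if $y=\pos(t_P)$ and position $y$ shows a head of time $t_P$. A diagonal check \emph{fails} if it is active and $P=1$.

\subsubsection{Forbidden pairs and involutions}
Let $(\sigma,\sigma')$ pass the static test. The pair $(\xi,\xi')$ is forbidden if one of its slots shows symbols that are not allowed, or if a diagonal check fails in one of its slots, or if the left cell violates the lock condition.

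Each slot $y$ contributes three involutions. If there is only one slot, the other three are the identity. The first is the \emph{flip}. It flips the work bit at $y$ if a non-diagonal check is active in the slot, and does nothing otherwise. So $1-V=2P$ when the non-diagonal check $P$ is active, and $1-V=0$ otherwise.

The other two are the \emph{steps}. Let $0\leq t<T$ be such that $\{\pos(t),\pos(t+1)\}=\{y,y+1\}$. Take any $(\xi,\xi')$ whose symbols in slot $y$ are those of a legal clock of time $t$. Apply $g_t$, and replace the two symbols by those of a legal clock of time $t+1$, with the new value of the bus. We \emph{match} the old pair with the new one, provided that both cells satisfy the lock condition in both pairs. The matches with even $t$ are disjoint, and exchanging all of them is an involution. The matches with odd $t$ give the last involution.

\begin{lemma}\label{lem:clock}
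The clock of a machine is legal if and only if all its slots show allowed pairs. Whether a given machine has a legal clock, and whether a given cell satisfies the lock condition, is not changed by any involution occurring in $H_k(w)$.
\end{lemma}
\begin{proof}
Suppose that all slots show allowed pairs. The first symbol is $\triangleleft$ or a head, the successor of $\triangleleft$ is $\triangleleft$ or a head, and the last symbol is not $\triangleleft$. Reading from the left, we therefore meet some symbols $\triangleleft$ and then a head. If its time is $t$, its position is $\pos(t)$. The next symbol is $\circ$ or $\triangleright$, as prescribed by $t$, and each of these can only be followed by itself. So the clock is legal. The converse holds by definition.

The clock of a machine is changed only by the steps of its own slots. These map legal clocks to legal clocks, and being involutions, they also map illegal clocks to illegal ones. A step acts only if the lock condition holds before and after, and flips do not affect that condition.
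\end{proof}

\subsection{Self-reference}\label{sec:selfreference}

It remains to choose the circuit of level $k$ so that it evaluates the rule of level $k+1$. We read the selector as a number $j\in\{0,\ldots,7\}$, and we set $V_0=V_7=1$ at every level.

\begin{prop}\label{prop:fixedpoint}
The circuits can be chosen so that the following holds for all large $k$. Let $\hat F,\hat V_j$ be the rule of level $k+1$ for the pair $(\hat\sigma,\hat\sigma')$. If the selector is $j$ and the other work bits are $0$, then the circuit of level $k$ replaces the data $(\hat\xi,\hat\xi')$ by $\hat V_j(\hat\xi,\hat\xi')$, sets the flag to the value of $\hat F$ at $(\hat\xi,\hat\xi')$, and leaves all other wires unchanged.
\end{prop}
\begin{proof}
Let $\pi$ be the code of any Turing machine. Run it for $2^k$ steps on the input $(\pi,1^{k+1},\hat\sigma,\hat\sigma',\hat\xi,\hat\xi',j)$, and read the first $1+2r_{k+1}$ bits of the tape. This defines a Boolean function $(f_1,f_2)$ of $(\hat\sigma,\hat\sigma',\hat\xi,\hat\xi',j)$, where $f_1$ is the first bit.

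The tableau of the computation is a Boolean circuit for this function, see e.g.~\cite{AroraBarak}. It consists of $\caO(4^k)$ copies of a block that depends on $\pi$ only, arranged in a grid. By computing, copying the result and uncomputing~\cite{Bennett}, we can add $f_1$ or $f_2$ to given wires with $\caO(4^k)$ reversible gates and scratch wires, the scratch wires starting and ending at $0$. We reserve $2r_{k+1}$ work bits as a spare register, and we let $\mathsf C(\pi,k)$ be the circuit that
\begin{enumerate}
\item adds $f_1$ to the flag and $f_2$ to the spare register,
\item swaps the spare register with the data,
\item adds $f_2$, evaluated on the new data, to the spare register.
\end{enumerate}
For fixed $\pi$ and large $k$ it uses at most $\ell_k=8^k$ gates and work bits, and we pad it with identity gates. Because of the grid structure, its $i$-th gate can be computed from $(\pi,k,i)$ by arithmetic on integers of $\caO(k)$ bits.

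Now let $\mathsf A$ be a Turing machine that, on input $(\pi,1^k,\sigma,\sigma',\xi,\xi',j)$, returns the values of $F$ and $V_j$ at $(\xi,\xi')$ for the rule of Section~\ref{sec:rule} with the circuit $\mathsf C(\pi,k)$. Its output is irrelevant if $k$ is too small for that rule to be defined. The machine $\mathsf A$ never runs $\pi$. It computes $\alpha_k$ and at most one gate of $\mathsf C(\pi,k)$, and it does arithmetic on the fields of the two cells. For fixed $\pi$, its running time is therefore polynomial in $k$.

We take $\pi$ to be the code of $\mathsf A$, and we use $\mathsf C(\pi,k)$ at level $k$. For large $k$, the machine $\mathsf A$ halts within $2^k$ steps on all inputs of level $k+1$. Hence $f_1$ and $f_2$ are given by $\hat F$ and $\hat V_j$. Since $\hat V_j$ is an involution, the third stage of the circuit returns the spare register to $0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

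\subsection{A single machine}

We first show that the checks of a machine measure the interaction $\hat h=h_{k+1}(\hat\sigma,\hat\sigma')$ of the data of its two colonies. The \emph{ancillas} of a machine are its bus and its work bits at the positions $y<\ell$. Let $\iota$ be the state of the ancillas in which the selector bits are $\ket+$ and all other bits are $0$. For a check $P$, we set
\begin{equation*}
\tilde P=U(t_P)^*\,P\,U(t_P).
\end{equation*}

\begin{lemma}\label{lem:single}
We have $\hat h\leq77\sum_P\tilde P$, where the sum runs over the $\ell+5$ checks. If $\hat h\chi=0$, then $\tilde P(\chi\otimes\iota)=0$ for all checks.
\end{lemma}
\begin{proof}
Let $\Pi$ be the projection onto $\iota$, let $\Pi'$ be the projection of the selector and the flag onto $\ket{+++0}$, and let $O=U(T)^*(1-\Pi')U(T)$. The input checks commute with each other, and so do the output checks. Hence
\begin{equation}\label{union}
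1-\Pi\leq\sum_{P\text{ input}}\tilde P,\qquad O\leq\sum_{P\text{ output}}\tilde P,
\end{equation}
and in each inequality the two sides have the same kernel.

Let $\chi$ be a vector of the data and $\chi'=(1-\hat F)\chi$. By Proposition~\ref{prop:fixedpoint},
\begin{equation*}
U(T)(\chi\otimes\iota)=\frac1{\sqrt8}\sum_{j=0}^7\Big(\hat V_j\chi'\otimes\ket{j,0}+\hat V_j\hat F\chi\otimes\ket{j,1}\Big),
\end{equation*}
where we display the selector and the flag only. Let $A=\sum_{j}(1-\hat V_j)$, so that $\hat h=\hat F+A$ and $0\leq A\leq12$. The average of the eight $\hat V_j$ is $1-A/8$. Therefore
\begin{equation}\label{defect}
\norm{O(\chi\otimes\iota)}^2=\norm\chi^2-\norm{(1-A/8)\chi'}^2\geq\Vert\hat F\chi\Vert^2+\tfrac1{16}\langle\chi',A\chi'\rangle.
\end{equation}
If $\hat h\chi=0$, then $\chi'=\chi$ and $A\chi=0$, so the middle expression vanishes. This proves the second claim.

For the first one, we note that $\langle\chi,A\chi\rangle\leq2\langle\chi',A\chi'\rangle+24\Vert\hat F\chi\Vert^2$. With~\eqref{defect}, this gives $\langle\chi,\hat h\chi\rangle\leq32\norm{O(\chi\otimes\iota)}^2$. Since $\hat h$ commutes with $\Pi$, any vector $\varphi$ of the data and the ancillas satisfies
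\begin{equation*}
\langle\varphi,\hat h\varphi\rangle\leq32\norm{O\Pi\varphi}^2+13\norm{(1-\Pi)\varphi}^2\leq64\norm{O\varphi}^2+77\norm{(1-\Pi)\varphi}^2.
\end{equation*}
We conclude by~\eqref{union}.
\end{proof}

\subsection{A row of machines}\label{sec:row}

In a given basis state, we call a machine \emph{sound} if its clock is legal and the first cells of its two colonies satisfy the lock condition. By Lemma~\ref{lem:clock}, soundness is conserved by every term of the Hamiltonian.

Consider $n\geq2$ consecutive colonies, numbered $1,\ldots,n$, that are joined by machines $1,\ldots,n-1$. Machine $i$ lives on the colonies $i$ and $i+1$. We restrict to the subspace in which these machines are sound. We also fix the values of all bits other than their clocks, their ancillas and the data of the $n$ colonies. The steps and checks of these machines do not change the fixed bits.

By~\eqref{lock}, the possible times $\bt=(t_1,\ldots,t_{n-1})$ form a set $\caC\subset\{0,\ldots,T\}^{n-1}$ defined by
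\begin{equation}\label{clockset}
t_i<\ell\quad\text{or}\quad t_{i+1}=0\qquad(1\leq i\leq n-2),
\end{equation}
and possibly by the further constraints $t_1=0$ and $t_{n-1}<\ell$. Whether these two are present depends on the fixed symbols on track $1$ of colony $1$ and on track $0$ of colony $n$. In all cases, $\caC$ is closed under lowering a coordinate. The subspace is $\bbC^{\caC}\otimes\caK$, where $\caK$ is the Hilbert space of the data and the ancillas.

We use an index $i$ for the operators of machine $i$, and we let $U(\bt)=\prod_iU_i(t_i)$. If $t_i\geq\ell$, then~\eqref{clockset} gives $t_{i-1}<\ell$ and $t_{i+1}=0$, so that the two neighbouring factors are the identity. The nontrivial factors of $U(\bt)$ therefore act on disjoint sets of qubits. For the same reason, $U(\bt+\bfe_i)=g_{i,t_i}U(\bt)$ whenever $\bt$ and $\bt+\bfe_i$ belong to $\caC$, where $\bfe_i$ is the $i$-th unit vector. We write a vector of the subspace as
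\begin{equation}\label{frame}
\psi=\sum_{\bt\in\caC}\ket\bt\otimes U(\bt)\varphi(\bt),\qquad\varphi(\bt)\in\caK.
\end{equation}
The sum of $\langle\psi,(1-V)\psi\rangle$ over all steps $V$ of the $n-1$ machines is then
\begin{equation*}
\Estep=\sum_i\ \sum_{\bt:\ \bt,\bt+\bfe_i\in\caC}\norm{\varphi(\bt+\bfe_i)-\varphi(\bt)}^2.
\end{equation*}
The checks of machine $i$ commute with $U_{i'}$ for $i'\neq i$, so the total expectation of the active checks is
\begin{equation*}
\Echeck=\sum_i\sum_P\ \sum_{\bt\in\caC:\ t_i=t_P}\Vert\tilde P_i\varphi(\bt)\Vert^2.
\end{equation*}
A non-diagonal check enters~\eqref{hk} with the coefficient $2$. At most one diagonal check is active in each slot, so $F$ is at least half the number of diagonal checks that fail in a pair of cells. It follows that the energy of $\psi$ in the $n$ colonies is at least $\Estep+\frac12\Echeck$.

\begin{lemma}\label{lem:row}
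Let $\hat w$ be the word encoded by the colonies $2,\ldots,n-1$. Then
\begin{equation*}
E_{k+1}(\hat w)\norm\psi^2\leq\ell^{14}\big(\Estep+\tfrac12\Echeck\big).
\end{equation*}
\end{lemma}
\begin{proof}
The terms of $H_{k+1}(\hat w)$ are the operators $\hat h_i$ with $2\leq i\leq n-2$. Fix such an $i$ and a check $P$. Starting from $\bt\in\caC$, we lower $t_{i-1}$ to $0$, then lower $t_{i+1}$ to $0$, and finally move $t_i$ to $t_P$, one unit at a time. This path stays in $\caC$ and has at most $3T$ edges. If $\bt^P$ is its endpoint, the Cauchy-Schwarz inequality gives
\begin{equation*}
\Vert\tilde P_i\varphi(\bt)\Vert^2\leq2\Vert\tilde P_i\varphi(\bt^P)\Vert^2+6T\sum_{\{\bt',\bt''\}}\norm{\varphi(\bt')-\varphi(\bt'')}^2,
\end{equation*}
where the sum runs over the edges of the path. Only three coordinates change along the path, so a given endpoint or edge arises from at most $(T+1)^3$ starting points. Moreover, a given edge is used for at most three values of $i$. We sum over $\bt$, $P$ and $i$, and use Lemma~\ref{lem:single}:
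\begin{equation*}
\sum_{\bt\in\caC}\langle\varphi(\bt),H_{k+1}(\hat w)\varphi(\bt)\rangle\leq77\,(T+1)^3\big(2\Echeck+18\,T(\ell+5)\,\Estep\big).
\end{equation*}
The left hand side is at least $E_{k+1}(\hat w)\norm\psi^2$. The claim follows from $T+1\leq\ell^3$ and $\ell\geq2^{12}$.
\end{proof}

We can now compare two successive levels for an arbitrary word.

\begin{prop}\label{prop:step}
Let $w$ be a word of level $k$ and $E=E_k(w)$. There are $J\leq2E+1$ disjoint subwords of $w$, called cores, with the following properties. Each core consists of consecutive colonies, and all its neighbouring pairs pass the static test. At most $4\ell(2E+1)$ cells lie outside the cores. The words $\hat w_1,\ldots,\hat w_J$ encoded by the cores satisfy
\begin{equation}\label{energystep}
\sum_{c=1}^JE_{k+1}(\hat w_c)\leq\ell^{14}E.
\end{equation}
\end{prop}
\begin{proof}
Since soundness is conserved, $H_k(w)$ has a normalized ground state in which each machine is either sound or unsound with certainty. Let $u$ be the number of unsound machines, and let $f$ be the number of pairs that fail the static test. By Lemma~\ref{lem:clock}, the two colonies of an unsound machine contain a forbidden pair in every basis state. A pair of cells lies in at most two machines, and in none if it fails the static test. Hence $f+u/2\leq E$.

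Cutting $w$ at the failing pairs gives $f+1$ pieces. Each consists of consecutive colonies and fewer than $2\ell$ other cells. We cut again at the junction of the two colonies of each unsound machine. This divides the colonies into at most $f+1+u\leq2E+1$ rows, in which all machines are sound. We remove the first and the last colony from each row, and we take the nonempty remainders as cores. The number of cells outside the cores is at most $2\ell(f+1)+2\ell(2E+1)\leq4\ell(2E+1)$.

For each row with a core, we decompose the ground state according to the values of the bits that were fixed above, and we apply Lemma~\ref{lem:row} to each component. This shows that the energy in the row is at least $\ell^{-14}E_{k+1}(\hat w_c)$. The rows are disjoint and all terms of $H_k(w)$ are nonnegative, so~\eqref{energystep} follows.
\end{proof}

\subsection{The drift of the phase}

If a pair $(\sigma,\sigma')$ of level $k$ passes the static test, there is a unique number $\delta_k(\sigma,\sigma')$ with
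\begin{equation}\label{delta}
\delta_k(\sigma,\sigma')\equiv p'-p-\Lambda_k\rho\pmod1,\qquad|\delta_k(\sigma,\sigma')|\leq\epsilon_k.
\end{equation}
For the other pairs we set $\delta_k=0$. The \emph{drift} of a word is
\begin{equation*}
D_k(w)=\sum_x\delta_k(\sigma_x,\sigma_{x+1}).
\end{equation*}
The static test alone allows a drift proportional to the length of the word. The next proposition, which is the heart of the proof, bounds it by the energy instead. Let
\begin{equation}\label{K}
K_k=\sum_{j\geq k}\epsilon_j\prod_{i=k}^j\ell_i^{16},\qquad\text{so that}\qquad K_k=\ell_k^{16}(\epsilon_k+K_{k+1}).
\end{equation}
The series converges, because its $j$-th term is at most $3\cdot2^{24j(j+1)-j^3}$.

\begin{prop}\label{prop:drift}
For every $k\geq k_0$ and every word $w$ of level $k$,
\begin{equation*}
|D_k(w)|\leq K_k\,(E_k(w)+1).
\end{equation*}
\end{prop}
\begin{proof}
We argue by induction on the length of $w$, for all $k$ simultaneously. The claim is trivial for a single cell. Let $E=E_k(w)$, and take the cores of Proposition~\ref{prop:step}.

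Consider one core, with colonies $1,\ldots,n$ encoding $\hat w_c=(\hat\sigma_1,\ldots,\hat\sigma_n)$. Let $p_i$ be the phase of the first cell of colony $i$, let $\hat p_i$ be the phase of $\hat\sigma_i$, and let $u_i=\hat p_i-p_i$. By~\eqref{refinement}, $0\leq u_i\leq\epsilon_k$. For $i<n$, let $d_i$ be the sum of $\delta_k$ over the $\ell$ pairs whose left cell is in colony $i$. Since $\ell\Lambda_k=\Lambda_{k+1}$, we obtain from~\eqref{delta} that
\begin{equation*}
d_i+u_{i+1}-u_i\equiv\hat p_{i+1}-\hat p_i-\Lambda_{k+1}\rho\pmod1,\qquad|d_i+u_{i+1}-u_i|\leq(\ell+1)\epsilon_k<\tfrac14.
\end{equation*}
Suppose that $(\hat\sigma_i,\hat\sigma_{i+1})$ passes the static test. Then $\delta_{k+1}(\hat\sigma_i,\hat\sigma_{i+1})$ differs from $d_i+u_{i+1}-u_i$ by an integer of modulus less than $1/2$, so the two are equal. The number of pairs of $\hat w_c$ that fail the test is at most $E_{k+1}(\hat w_c)$. The $u_i$ telescope, and we get
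\begin{equation*}
\Big|\sum_{i<n}d_i-D_{k+1}(\hat w_c)\Big|\leq\epsilon_k+(\ell+1)\epsilon_k\,E_{k+1}(\hat w_c).
\end{equation*}

The pairs of $w$ that are not counted in any $d_i$ have their left cell outside the cores or in the last colony of a core. There are at most $5\ell(2E+1)$ of them, and each contributes at most $\epsilon_k$. Summing over the cores and using~\eqref{energystep},
\begin{equation*}
\Big|D_k(w)-\sum_cD_{k+1}(\hat w_c)\Big|\leq(5\ell+1)\epsilon_k(2E+1)+(\ell+1)\ell^{14}\epsilon_kE\leq\ell^{16}\epsilon_k(E+1).
\end{equation*}
The words $\hat w_c$ are shorter than $w$, so the induction hypothesis gives
\begin{equation*}
\sum_c|D_{k+1}(\hat w_c)|\leq K_{k+1}\big(\ell^{14}E+2E+1\big)\leq\ell^{16}K_{k+1}(E+1).
\end{equation*}
The claim follows from~\eqref{K}.
\end{proof}

\subsection{States of zero energy}

We now turn to the existence of zero modes. They are passed from one level down to the next.

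\begin{lemma}\label{lem:lift}
Let $w$ consist of $n\geq3$ colonies, with all neighbouring pairs passing the static test, and let $\hat w$ be the word that it encodes. Let $w'$ be the subword made of the colonies $2,\ldots,n-1$. If $E_{k+1}(\hat w)=0$, then $E_k(w')=0$.
\end{lemma}
\begin{proof}
We use the setting of Section~\ref{sec:row}, with $\circ$ on track $1$ of the first cell of colony $1$, and a head of time $0$ on track $0$ of the first cell of colony $n$. Let $\chi\neq0$ be in the kernel of $H_{k+1}(\hat w)$, and define $\psi$ by~\eqref{frame} with $\varphi(\bt)=\chi\otimes\iota^{\otimes(n-1)}$ for all $\bt\in\caC$. Then $\Estep=0$, and $\Echeck=0$ by Lemma~\ref{lem:single}.

Every slot in $w'$ belongs to one of the $n-1$ machines, so $\psi$ is invariant under all steps and flips in $w'$. All clocks are legal, the lock condition holds, and no diagonal check fails, so $F\psi=0$ for all pairs in $w'$. Thus $(H_k(w')\otimes1)\psi=0$.
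\end{proof}

We define the \emph{ideal strings} $\sigma_k(x)$, for $k\geq k_0$ and integers $x\geq0$, as follows. The address is $a=x\bmod\ell_k$. The phase consists of the first $b_k$ digits of the fractional part of $x\Lambda_k\rho$, and $q$ is the phase of $\sigma_k(x-a)$. The unused bits are $0$. The bit $s$ is $0$ if $x=0$ or $a\geq r_{k+1}$. Otherwise it is the $(a+1)$-th bit of $\sigma_{k+1}(\lfloor x/\ell_k\rfloor)$. This is a definition by induction on $x$.

The first $b_k$ digits of the phases of $\sigma_{k+1}(x)$ and $\sigma_k(\ell_kx)$ agree, which gives condition~(ii) of the static test. Condition~(iii) holds because each truncation error lies in $[0,2^{-b_k})$, and~(i) is clear. Hence all pairs $(\sigma_k(x),\sigma_k(x+1))$ pass the test, and the colony that starts at $\ell_kx$ encodes $\sigma_{k+1}(x)$. We call a word of consecutive ideal strings \emph{ideal}.

\begin{prop}\label{prop:zero}
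There are arbitrarily long ideal words $w$ of level $k_0$ with $E_{k_0}(w)=0$.
\end{prop}
\begin{proof}
Fix $k>k_0$ and consider the word $(\sigma_k(1),\ldots,\sigma_k(5))$. Take a basis state with $\circ$ on all tracks. All slots show allowed pairs, namely those of the legal clock of time $0$. There is no head and no cell of address $0$. So this state has zero energy.

By Lemma~\ref{lem:lift}, an ideal word of level $j+1$ with $n\geq5$ cells and zero energy yields an ideal word of level $j$ with $(n-2)\ell_j>n$ cells and zero energy. Descending from $k$ to $k_0$, we obtain a word with more than $k-k_0$ cells.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:final}

It remains to write the chain of level $k_0$ in terms of spins, and to tie the drift to the charge. Let
\begin{equation*}
B=\Lambda_{k_0},\qquad r=r_{k_0},\qquad K=K_{k_0},\qquad\kappa=\lfloor B\rho\rfloor,\qquad\alpha=B\rho-\kappa.
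\end{equation*}
Since $0<\rho<1$, we can take $k_0$ so large that $u:=\kappa-1-2r\geq1$ and $v:=B-\kappa-1-2r\geq3$.

\subsubsection{The interaction}
A \emph{block} is a configuration of $B$ consecutive spins of the form
\begin{equation*}
1\ \ \nu\ \ \overline{\sigma}\ \ \overline{\xi}\ \ 1^u\ \ 0^v,
\end{equation*}
where $\nu\in\{0,1\}$, $(\sigma,\xi)$ is the content of a cell of level $k_0$, and the bar replaces each bit $0$ by $01$ and each bit $1$ by $10$. The charge of a block is $\kappa+\nu$.

Two blocks at different places cannot overlap. Indeed, the right one starts with a $1$, so it would contain the final pattern $10^v$ of the left one. But a block contains this pattern only at its end, because its other runs of zeros have length at most $2$.

Let $G_x$ be the projection onto the configurations that show a block at the sites $x,\ldots,x+B-1$. For two adjacent blocks, let $p,p'$ be their phases and let $\nu$ be the bit of the left one. We set $M=0$ if
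\begin{equation}\label{chargetest}
|p'-p+\nu-\alpha|\leq\tfrac14,
\end{equation}
and $M=1$ otherwise. The interaction has range $R=2B$ and is given by
\begin{equation}\label{interaction}
h=\Big(1-\sum_{x=1}^BG_x\Big)+G_0G_B\,\big(h_{k_0}+M\big).
\end{equation}
Here $h_{k_0}$ acts on the dynamic strings of the two blocks, with their static strings as parameters. Since blocks do not overlap, the first term is the projection onto the configurations in which site $B$ is not covered by a block. Thus $h\geq0$. It has integer matrix elements, and it conserves charge because it only exchanges pairs $01$ and $10$.

\subsubsection{The kernel}
Take an ideal word from Proposition~\ref{prop:zero}, together with a zero mode of its Hamiltonian. We write the cell $\sigma_{k_0}(x)$ as a block with
\begin{equation*}
\nu=\lfloor(x+1)B\rho\rfloor-\lfloor xB\rho\rfloor-\kappa\in\{0,1\}.
\end{equation*}
All sites are covered, and the left hand side of~\eqref{chargetest} is less than $2^{-b_{k_0}}$. Hence $H_{[L]}$ has a nontrivial kernel for arbitrarily large $L$. Since $h\geq0$, the same is true for all $L\geq R$.

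\subsubsection{The lower bound}
The terms of $H_{[L]}$ turn blocks into blocks, and they cannot create a new block, which would overlap an existing one. So they conserve the positions of the blocks, their static strings and bits $\nu$, and all uncovered spins. We fix these data. The charge $Q_{[L]}$ is then a number. Let $E$ be the lowest eigenvalue of $H_{[L]}$ in this sector, and let $z$ be the number of uncovered sites.

The blocks form at most $z+1$ maximal sequences of adjacent blocks. For such a sequence $\gamma$, let $w_\gamma$ be its word of static strings, and let $E_\gamma$ be the sum of $E_{k_0}(w_\gamma)$ and the number of its pairs that violate~\eqref{chargetest}. The first term of~\eqref{interaction} tests all but at most $2B$ sites of the chain, so that
\begin{equation}\label{sector}
z+\sum_\gamma E_\gamma\leq E+2B.
\end{equation}

Let $\gamma$ have $n$ blocks, with bits $\nu_i$, static strings $\sigma_i$ and phases $p_i$. Its charge exceeds $\rho nB$ by $\sum_i(\nu_i-\alpha)$. If the pair $(i,i+1)$ passes the static test and satisfies~\eqref{chargetest}, then
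\begin{equation*}
\nu_i-\alpha=\delta_{k_0}(\sigma_i,\sigma_{i+1})-(p_{i+1}-p_i),
\end{equation*}
because the two sides differ by an integer of modulus less than $1/2$. There are at most $E_\gamma$ other pairs, and for them the two sides differ by at most $3$. The phases telescope, and Proposition~\ref{prop:drift} yields
\begin{equation*}
\Big|\sum_{i=1}^n(\nu_i-\alpha)\Big|\leq|D_{k_0}(w_\gamma)|+3E_\gamma+2\leq(K+3)(E_\gamma+1).
\end{equation*}
Each uncovered site contributes at most $1$ to $|Q_{[L]}-\rho L|$. Summing over $\gamma$ and using~\eqref{sector}, we conclude that
\begin{equation*}
|Q_{[L]}-\rho L|\leq z+(K+3)\Big(\sum_\gamma E_\gamma+z+1\Big)\leq(K+4)(E+2B+1).
\end{equation*}
This holds in every sector, which proves~\eqref{main} with $\Delta=1/(K+4)$ and $C=2B+1$. \qed

\end{document}
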